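\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\title{\textsc{The KPZ relation on the uniform infinite planar triangulation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Build the uniform infinite planar triangulation from equilateral triangles, map it conformally onto the plane, and rescale so that the unit disc holds $N$ triangles. Give each triangle the weight $(\text{diameter})^{2x}$. We prove that the resulting measure, divided by exactly $N^{1-\Delta}$, converges to a multiple of $e^{\gamma(1-\Delta)h}$. Here $h$ is the Liouville field, $\gamma=\sqrt{8/3}$, and $x$ and $\Delta$ satisfy the Knizhnik--Polyakov--Zamolodchikov (KPZ) equation. This holds for every $x\ge0$ for which the limit is a subcritical chaos.

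The KPZ relation therefore holds on the lattice itself. For example, a randomly placed segment crosses on average of order $N^{(5-\sqrt{13})/4}$ triangles. We also find the multifractal spectrum of the large triangles. The main step is a coupling in which the uniformization agrees with Liouville quantum gravity at every location and at every scale, almost down to single triangles.
\end{abstract}

\section*{Introduction}
How many triangles of a large random triangulation does a straight line cross? The question makes sense once the triangulation is drawn conformally in the plane, and physics has had an answer since the late 1980s \cite{KPZ,Da,DK}. A set of Euclidean dimension $2-2x$ should meet about $N^{1-\Delta}$ out of $N$ triangles, where
\begin{equation}\label{kpz}
x=\frac{\gamma^2}4\Delta^2+\Big(1-\frac{\gamma^2}4\Big)\Delta,\qquad\gamma=\sqrt{8/3}.
\end{equation}
More precisely, a lattice quantity of Euclidean weight $x$ should acquire in the limit the factor $e^{\gamma(1-\Delta)h}$, where $h$ is the field of Liouville quantum gravity (LQG); see \cite[Section 4.2]{Va}.

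Curien \cite{Cu} began the rigorous study of these predictions for uniformized triangulations. Under an unproved hypothesis he obtained one KPZ exponent, the dimension $1/3$ of the boundary measure in the half-plane, and he raised the problem in the full plane. Two bodies of work bear on it.

\paragraph{KPZ in the continuum.} Equation \eqref{kpz} is a theorem when the triangles are replaced by balls, squares or SLE segments of given LQG mass \cite{DS,RV,GHM}. These results start from the Gaussian free field (GFF), and no uniform triangulation appears in them.

\paragraph{Conformal embeddings of maps.} Convergence to LQG is known for mated-CRT maps under the Tutte embedding \cite{GMS2} and for uniform triangulations under the Cardy embedding \cite{HS2}. Recent preprints prove it under Riemann uniformization for tree-weighted maps \cite{Ho,HY} and for Fortuin--Kasteleyn maps \cite{OA}. See also \cite{HWWM} on circle packings of simple triangulations.

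These limit theorems are macroscopic, and they do not give \eqref{kpz} on the lattice. The size of one triangle is a product of about $\log N$ ratios, one for each scale. Moreover, the triangles responsible for \eqref{kpz} are in general a polynomially small fraction of all triangles and cover a polynomially small area. Convergence of the area measure says nothing about them.

\subsection*{KPZ on the lattice}
Consider the uniform infinite planar triangulation (UIPT) without loops \cite{AS}. Let $\mathbf T$ be the Riemann surface obtained by making its triangles equilateral. It is conformally equivalent to $\C$ \cite{GR}. Take a uniformization which sends the root vertex to $0$ and for which the preimage of the unit disc $\D$ has the area of $N$ triangles. Compose it with an independent uniform element of $O(2)$, and call the result $\psi_N$.

Let $h^*$ be the field of a $\gamma$-quantum cone with apex at $0$, scaled so that $\D$ has mass $1$, and uniformly rotated. For $|\alpha|<2$ let $e^{\alpha h^*}dz$ be its Gaussian multiplicative chaos. We write $o_T$ for the center of a triangle $T$. The \emph{size} of a set is either its diameter or its inradius; both choices are allowed.

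\begin{theorem}\label{main}
Let $0\le x<2+5/\sqrt6$. Let $\Delta=(\sqrt{1+24x}-1)/4$ be the nonnegative root of \eqref{kpz}, and put $\alpha=\gamma(1-\Delta)\in(-2,\gamma]$. There is a constant $C_x\in(0,\infty)$, depending also on the choice of size, such that
$$
\frac1{N^{1-\Delta}}\sum_T\size\big(\psi_N(T)\big)^{2x}\,\delta_{\psi_N(o_T)}
\ \xrightarrow[N\to\infty]{(d)}\ C_x\,e^{\alpha h^*}dz
$$
for the vague topology on $\C\setminus\{0\}$. The convergence is joint for finitely many values of $x$, with the same field $h^*$.
\end{theorem}

The case $x=0$ is the convergence of the area measure, as in the works above. The point of the theorem is that it covers the other weights, with no correction to the power of $N$.

Let $\mathcal T_N$ be the set of images $\psi_N(T)$ with $1<|\psi_N(o_T)|<2$. We write $|X|$ for the area of a set $X$ and $X^{+\eps}$ for its open $\eps$-neighborhood. As in \cite{DS}, dimensions are measured through expectations.

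\begin{corollary}[Geometric KPZ relation]\label{geo}
Let $X$ be a random compact set, independent of the map, with $E|X^{+\eps}|=\eps^{2x+o(1)}$ as $\eps\to0$, for some $x\in(0,1]$. Put
$$
\mathcal N_N=\int_\C E\big[\#\{T\in\mathcal T_N:T\cap(X+w)\ne\varnothing\}\bigm|\mathcal T_N\big]\,dw .
$$
Then $\mathcal N_N=N^{1-\Delta+o(1)}$ in probability. If $E|X^{+\eps}|\asymp\eps^{2x}$, then $\mathcal N_N/N^{1-\Delta}$ is tight in $(0,\infty)$.
\end{corollary}

A segment has $x=1/2$, which gives the exponent $(5-\sqrt{13})/4$. The values $x=1/3$ and $x=5/8$ of the Brownian frontier and cut points give $1/2$ and $1/4$, as predicted in \cite{Du}.

\begin{corollary}[Multifractal spectrum]\label{spec}
Let $\beta_*=\frac32(5-2\sqrt6)\approx0.1515$. In probability, the largest diameter in $\mathcal T_N$ is $N^{-\beta_*+o(1)}$, and for $\beta_*<\beta<3/2$,
$$
\#\{T\in\mathcal T_N:\diam T\ge N^{-\beta}\}=N^{\frac54-\frac3{16\beta}-\frac\beta{12}+o(1)} .
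$$
\end{corollary}

\subsection*{Strategy}
The UIPT is encoded by a random walk \cite{Be,BHS}, and the quantum cone by a Brownian motion \cite{DMS}. Following Gwynne, Holden and Sun \cite{GHS2}, we couple the two with a polylogarithmic error. This gives a rough drawing $F$ of $\mathbf T$ on the cone. Our coupling is a variant of the Koml\'os--Major--Tusn\'ady scheme \cite{KMT} that can be recomputed locally at the price of changing very few steps. Holden \cite{Ho} adapts that scheme to LQG for a related purpose. The use of Poisson times to gain locality is taken from \cite{CG}.

We then measure how far $F$ is from being holomorphic over a square, by the least $\bar\partial$-energy of a map with the same boundary values. The key lemma is deterministic. It says that this energy drops by a fixed factor from one scale to a larger one, provided that the Hopf differential averages to zero. The Hopf differential changes sign under a quarter turn, so rotation invariance of the GFF supplies the cancellation. Iterating a subadditive energy is an idea from quantitative homogenization \cite{ASm}, and homogenization of conformal structures is studied in \cite{IM}. The outcome is Theorem \ref{allscales}: a true conformal chart differs from $F$ by a near-isometry, at all scales but the very smallest.

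This determines the sums in Theorem \ref{main} up to a factor $\exp(C(\log\log N)^3)$. We remove that factor by averaging at an intermediate scale, where the errors are much smaller than its inverse.

Section \ref{s1} collects the known results that we use. Section \ref{s2} builds the coupling, Section \ref{s3} proves the deterministic lemma, and Section \ref{s4} iterates it. The results above are proved in Section \ref{s5}, and Section \ref{s6} lists some open questions.

\section{Background on the UIPT and the quantum cone}\label{s1}
Constants $C,c>0$ may change from line to line. Throughout, $n$ is a large real number. We write $X\lesssim Y$ for $X\le(\log n)^CY$. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$. The center of a square $P$ is $z_P$.

\subsection{The word of the UIPT}
The UIPT is built from a bi-infinite word of independent uniform letters $\mathsf a,\mathsf b,\mathsf c$ \cite{Be,BHS}. After step $i$, the part already built is bounded by a bi-infinite path. This path consists of an \emph{active edge} $e_i$, a left stack of edges and a right stack of edges.
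\begin{itemize}
\item A letter $\mathsf a$ (resp.\ $\mathsf b$) glues a new triangle $T_i$ on the active edge. Its left (resp.\ right) free side is pushed on the left (resp.\ right) stack, and its other free side becomes active.
\item A letter $\mathsf c$ pops the top edge of both stacks. The older of these two edges is glued to the active edge, and the younger one becomes active.
\end{itemize}
The root is $e_0$. The heights $(\cL_i,\cR_i)$ of the stacks form a walk with steps $(1,0)$, $(0,1)$, $(-1,-1)$, which we start from $0$. Put $d_\cL(i,j)=\cL_i+\cL_j-2\min_{[i,j]}\cL$, and use the same notation for other paths. Two steps are \emph{linked} if $d_\cL(i,j)\le1$ or $d_\cR(i,j)\le1$. The first three facts below can be read off the construction.
\begin{enumerate}[(W1)]
\item Every edge is $e_i$ for exactly one $i$, and $e_i$ touches $e_{i+1}$. The two triangles along $e_i$ were created at steps linked to $i$ and to $i+1$ respectively.
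\item The edges $e_i$ and $e_j$ are joined by a path of at most $d_\cL(i,j)$ edges, which goes down the two left stacks. The same holds with $\cR$.
\item The letters in an interval determine which sides of the triangles created in that interval are glued to each other.
\item The degrees of the endpoints of $e_i$ have exponential tails \cite[Lemma 4.2]{AS}.
\end{enumerate}

\subsection{The field}
We refer to \cite{BP} for this subsection. Put $Q=2/\gamma+\gamma/2=5/\sqrt6$. For a field $h$, let $h_r(z)$ be its circle average. For $|\alpha|<2$ let $\mu_\alpha=\lim_{r\to0}r^{\alpha^2/2}e^{\alpha h_r(z)}dz$. We call $\mu=\mu_\gamma$ the mass. Let $\hat h$ be the whole-plane GFF with $\hat h_1(0)=0$. Its covariance in $\D$ is $-\log|z-w|$.
\begin{enumerate}[(G1)]
\item If $B(z,r)\subset\D$, the restriction of $\hat h(z+r\,\cdot)-\hat h_r(z)$ to $\D$ is a copy of $\hat h|_\D$ independent of $\hat h_r(z)$.
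\item For $\hat h$, for $B(z,r)\subset\D$ and for real $p<4/\alpha^2$, we have $E\mu_\alpha(B(z,r))^p\asymp r^{2p-\alpha^2p(p-1)/2}$.
\item Consider $\hat h-\alpha'\log|\cdot|$ with $\alpha\alpha'<2+\alpha^2/2$. With probability $1-O(\eps^c)$, every ball of radius $\eps$ in $\D$ has $\mu_\alpha$-measure between $\eps^C$ and $\eps^c$.
\end{enumerate}
From now on $h$ is the field of the $\gamma$-quantum cone in the circle average embedding. Thus $h=\hat h-\gamma\log|\cdot|$ in $\D$. Adding a constant to $h$ does not change the law of the surface \cite{DMS}.

\subsection{The curve}
Let $\eta$ be an independent whole-plane space-filling SLE$_6$ \cite{MS}, parametrized by mass with $\eta(0)=0$. Up to parametrization, its law is invariant under translations, rotations and dilations.
\begin{enumerate}[(S1)]
\item After its first visit to a given point $z$ and before leaving $B(z,r)$, the curve covers a ball of radius $\eps r$, except with probability $Ce^{-c/\eps}$ \cite[Lemma 3.6]{GHM}. Except with probability smaller than any power of $\eps$, every segment of $\eta$ in $\D$ of diameter at least $\eps$ covers a ball of radius $\eps^2$ \cite[Proposition 3.32]{GHS3}.
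\item With probability $1-O(\eps^c)$, all visits to $B(0,\eps)$ occur in a time interval during which $\eta$ stays in $\D$. This follows from \cite[Proposition 6.2]{HS1} and (S1). With probability $1-O(\eps^c)$ we also have $\eta^{-1}(\D)\subset[-1/\eps,1/\eps]$ \cite[Lemma A.4]{GHS1}.
\item The unparametrized curve is a function of a second whole-plane GFF $h^{\rm IG}$, defined modulo multiples of a fixed constant. The excursions of $\eta$ in a ball are determined by $h^{\rm IG}$ in any larger concentric ball \cite[Lemma 2.4]{GMS1}.
\end{enumerate}

We use the mating-of-trees theorem \cite[Theorems 1.9, 1.11 and Section 8.2]{DMS} in the following form. The variations $(L_t,R_t)$ of the left and right quantum boundary lengths of $\eta((-\infty,t])$ form a Brownian motion with correlation $1/2$. We normalize it to have the covariance of one step of $(\cL,\cR)$. Moreover, $\eta(s)=\eta(t)$ if and only if $s$ and $t$ are joined by a finite chain of times in which consecutive terms satisfy $d_L=0$ or $d_R=0$.

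The increments of $(L,R)$ on an interval $I$ are determined by the field near $\eta(I)$ and by any segment of $\eta$ that covers a neighborhood of $\eta(I)$. Masses and lengths are preserved by the change of coordinates $h\mapsto h(z+w\,\cdot)+Q\log|w|$. Adding $y$ to $h$ multiplies them by $e^{\gamma y}$ and $e^{\gamma y/2}$ respectively.

\section{Drawing the UIPT on the cone}\label{s2}

\subsection{The coupling}
Independently of $(h,\eta)$, take a Poisson process $(t_i)$ of rate $n$ on $\R$, with $t_0<0<t_1$. Step $i$ will take place at time $t_i$. Take also a Poisson process of unit intensity on $\R\times\R_+$. We call its atoms \emph{cuts}, and their second coordinates \emph{marks}. Split $[-n,n]$ at the cut with the smallest mark, split both parts in the same way, and so on. The resulting intervals are the \emph{nodes}. An interval inside $(-n,n)$ is a node exactly when its endpoints are cuts with smaller marks than all the cuts between them.

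Suppose we are given Poisson points of rate $\lambda$, a number $p\in(0,1)$, and an independent Brownian motion $W$ of variance $p(1-p)\lambda$ per unit time. A \emph{pass} selects some of the points as follows. For an interval $I$, let $k_I$ be its number of points, $j_I$ its number of selected points, and $W(I)$ the increment of $W$. For $I=[-n,n]$, let $j_I$ be the nondecreasing function of $W(I)$ that is binomial with parameters $(k_I,p)$. If a node $I$ splits into $I'$ and $I''$ with $|I'|=\theta|I|$, put
$$
\zeta_I=\frac{W(I')-\theta W(I)}{\sqrt{p(1-p)\theta(1-\theta)\lambda|I|}} .
$$
Let $j_{I'}$ be the nondecreasing function of $\zeta_I$ that has the hypergeometric law determined by $j_I$, $k_{I'}$ and $k_{I''}$.

We make a first pass with the points $t_i$, $p=1/3$ and $W=-\sqrt n(L+R)/3$. The selected points get the letter $\mathsf c$. We make a second pass with the remaining points, $p=1/2$ and $W=\sqrt n(L-R)/2$. The selected points get $\mathsf a$ and the others get $\mathsf b$. Outside $[-n,n]$ we use independent letters.

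To \emph{restart in a node $I$} means to run both passes inside $I$ only, taking for $j_I$ the integer of $[0,k_I]$ closest to $pk_I+W(I)$.

\begin{lemma}\label{kmt}
The letters are independent, uniform, and independent of $(t_i)$. With high probability:
\begin{enumerate}[(i)]
\item $|(\cL_i,\cR_i)-\sqrt n(L_t,R_t)|\lesssim1$ whenever $t\in[t_{i-1},t_i]\subset[-n,n]$;
\item restarting in any node changes $\lesssim1$ letters;
\item all nodes of length at least $n^{-5}$ have depth at most $\log^2n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given the points and the nodes, the $\zeta_I$ and $W([-n,n])$ are independent Gaussian variables. So a pass selects the points independently with probability $p$. Since $L+R$ and $L-R$ are independent, the first assertion follows. The squared lengths of the nodes of depth $k$ have expected sum $4n^2(2/3)^k$, which gives (iii).

Let $Z$ be a sum of independent Bernoulli variables, of variance $v^2$, written as a nondecreasing function of a standard Gaussian $\zeta$. Then
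\begin{equation}\label{quant}
|Z-EZ-v\zeta|\le C(1+\zeta^2).
\end{equation}
For $1+\zeta^2\le cv^2$ this is the classical quantile inequality \cite{KMT,MZ}. Otherwise it follows from Bernstein's inequality. Hypergeometric variables are such sums \cite{VM}.

Consider one pass. Put $m_I=\lambda|I|$ and $E_I=j_I-pk_I-W(I)$. W.h.p.\ the following holds with $q=\log^2n$. All intervals $I\subset[-n,n]$ satisfy $|\sqrt{k_I}-\sqrt{m_I}|\le q$ and $|W(I)|\le q(1+\sqrt{m_I})$. All nodes of length at least $n^{-5}$ satisfy $|\zeta_I|\le q$.

Suppose that $m_I\ge q^8$ and $|E_I|\le q^4$. Then $j_I/k_I=p+O(q/\sqrt{m_I})$ and $k_{I'}/k_I=\theta+O(q/\sqrt{m_I})$. The hypergeometric variance is $\frac{j_I}{k_I}(1-\frac{j_I}{k_I})\frac{k_{I'}k_{I''}}{k_I-1}$, so its square root is within $O(q)$ of the denominator of $\zeta_I$. By \eqref{quant},
$$
E_{I'}=\frac{k_{I'}}{k_I}E_I+O(q^2),
$$
and likewise for $I''$. By induction and (iii), $E_I=O(q^3)$ for all nodes with $m_I\ge q^8$. Shorter intervals trivially satisfy $|E_I|\lesssim1$. Any interval is a union of $O(q)$ nodes and two such short intervals. This proves (i).

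After increasing $q$, the same induction applies to a restart, even if $\lesssim1$ points have been added or removed. For a fixed set of points, both $j_{I'}$ and $j_{I''}$ are nondecreasing in $j_I$. Changing $j_I$ by $k$ therefore changes the status of exactly $k$ points. So a restart alters $\lesssim1$ points in the first pass.

For the second pass, consider the $\lesssim1$ nodes of length at least $1/n$ that contain an altered point. A child of one of them that is not in this family is of one of two kinds. Either it is shorter than $1/n$ and contains $\lesssim1$ points. Or it has the same points in both runs, and then its two values of $j$ differ by $\lesssim1$, because both errors $E$ are $\lesssim1$. In both cases $\lesssim1$ letters change in it. This proves (ii).
\end{proof}

\subsection{A rough drawing}
Let $\mathbf T$ be the UIPT built from these letters. Put $z_i=\eta(t_i)$, and call $\eta([t_{i-1},t_i])$ the \emph{cell} of step $i$. Let $\cE'_n$ be the event that Lemma \ref{kmt}(i)--(iii) and the following statements hold.
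\begin{enumerate}[(E1)]
\item $\eta^{-1}(\D)\subset[-\sqrt n,\sqrt n]$, and every step linked to a step of this interval takes place in $[-n/2,n/2]$.
\item If $|t_i|\le n$, the endpoints of $e_i$ have degree at most $\log^2n$. Moreover, for every $k\ge\log n$, at most $k^5$ steps $j$ satisfy $\min(d_\cL,d_\cR)(i,j)\le k$.
\item Every cell meeting $B(0,0.9)$ has mass in $[n^{-5},n^{-1}\log^2n]$ and diameter in $[n^{-C},n^{-c}]$. Its diameter is $\lesssim$ its inradius.
\item For every dyadic square $P\subset\D$ of side $r\ge n^{-C}$, the ball $B=B(z_P,5r)$ contains at most $2n\mu(B)+\log^2n$ points $z_i$.
\end{enumerate}
This event has high probability. Indeed, (E1) follows from (S2), because w.h.p.\ both coordinates reach much lower values on each side of $[-\sqrt n,\sqrt n]$. The degrees in (E2) are controlled by (W4). From each $j$ with $d_\cL(i,j)\le k$, the walk run away from $i$ has probability at least $c$ to drop below $\cL_i-k$ within $k^2$ steps, and after that there is no further such $j$. This gives the rest of (E2). The bounds on the diameters in (E3) come from (G3) and (S1). For the inradius, apply the first part of (S1) with $\eps=\log^{-2}n$ to all points of a polynomially fine grid and all dyadic radii. By the second part of (S1), every segment of diameter $n^{-C}/3$ covers a grid point. Finally, (E4) is a Poisson tail bound.

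Let $F$ send each vertex to $z_i$, where $T_i$ is the first triangle incident to it, and extend $F$ affinely to the triangles. We restrict $F$ to the union of the $T_i$ with $z_i\in B(0,0.7)$. For $V\subset B(0,0.6)$ write $\Sigma(V)=F^{-1}(V)$.

For forms of type $(1,0)$ put $\langle\omega,\omega'\rangle=\frac i2\omega\wedge\overline{\omega'}$, $|\omega|^2=\langle\omega,\omega\rangle$ and $\|\omega\|^2=\int|\omega|^2$. The energy form of a function $G$ is $|dG|^2=|\partial G|^2+|\partial\bar G|^2$. Its Jacobian form is $J_G=|\partial G|^2-|\partial\bar G|^2=\frac i2dG\wedge d\bar G$.

We say that $F$ is \emph{$(K,r)$-regular} on an open set $U$ if:
\begin{enumerate}[(R1)]
\item $\int_{\Sigma(P)}|dF|^2\le K|P|$ for every square $P\subset U$ of side at least $r$;
\item for every convex set $V$ with $V^{+r}\subset U$, there is a simply connected domain $\Omega$ with $\Sigma(V)\subset\Omega\subset\Sigma(V^{+r})$.
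\end{enumerate}
A ball $B(z,r)$ is \emph{$M$-fine} if every cell $\mathcal C$ meeting $B(0,0.9)$ satisfies
$$M\diam\mathcal C\le\max(r,\dist(z,\mathcal C)).$$

\begin{proposition}\label{rough}
There is a power of two $A$, with $\log^4n\le A\lesssim1$, such that the following holds on $\cE_n'$. The set $\Sigma(B(0,0.6))$ is open in $\mathbf T$, and $F$ maps it properly onto $B(0,0.6)$ with degree $\pm1$. If $U\subset B(0,1/2)$ and all the balls $B(z,r)$ with $z\in U$ are $A$-fine, then $F$ is $(A,r)$-regular on $U$.
\end{proposition}
\begin{proof}
\textsc{Clusters.} Let $z_i\in B(0,0.85)$ and $d_\cL(i,j)\le1$. Then $\sqrt n\,d_L(t_i,t_j)\lesssim1$. The curve $\eta$ factors through the tree coded by $L$. The image of the geodesic from $t_i$ to $t_j$ in this tree is connected, and it is covered by cells of steps $k$ with $d_\cL(i,k)\lesssim1$. By (E2) there are $\lesssim1$ such cells. The same holds with $\cR$.

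Now go around the vertices of a triangle $T_i$ with $z_i\in B(0,0.8)$, using (W1). We obtain a family $\mathcal F_i$ of $\lesssim1$ cells with connected union. This union contains $z_j$ whenever $T_j$ touches $T_i$ or $e_j$ is a side of $T_i$. In particular its convex hull contains $F(T_i)$. By (E2), each cell belongs to $\lesssim1$ of these families. With (E3), this shows that $\Sigma(B(0,0.6))$ is open and that $F$ is proper on it.

Call \emph{cluster} the convex hull of a connected union of at most $A/100$ cells meeting $B(0,0.9)$. If $B(z,r)$ is $A$-fine, summing the diameters of the cells shows that every cluster $\mathcal K$ satisfies
\begin{equation}\label{cluster}
\diam\mathcal K\le\tfrac1{99}\max(r,\dist(z,\mathcal K)).
\end{equation}

\textsc{Energy.} By Cauchy--Schwarz and (E3),
$$\int_{T_i}|dF|^2\le C(\diam F(T_i))^2\lesssim\sum_{\mathcal C\in\mathcal F_i}|\mathcal C|.$$
Sum over the triangles meeting $\Sigma(P)$. By \eqref{cluster}, all the cells involved lie in the square with the same center as $P$ and twice its side. This gives (R1) for $A$ large.

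\textsc{Lifting paths.} Suppose that the cells of $i$ and $j$ share a point $z\in B(0,0.58)$. By the mating-of-trees theorem and Lemma \ref{kmt}(i), $i$ and $j$ are joined by a chain of steps whose cells contain $z$, in which consecutive steps satisfy $\min(d_\cL,d_\cR)\lesssim1$. By (W2), $e_i$ and $e_j$ are then joined by a path whose image under $F$ is covered by clusters containing $z$.

Now let $\pi$ be a path in $B(0,0.57)$ from $F(p)$ to $F(p')$, with $p\in T_i$ and $p'\in T_j$. Extend it by two segments so that it goes from $z_i$ to $z_j$, and follow the cells that it meets. We get a path from $p$ to $p'$, which we call a lift of $\pi$. Each point of its image is joined to $\pi$ by a chain of at most two clusters.

\textsc{Proof of (R2).} By lifting segments of $V$ and using \eqref{cluster}, we see that $\Sigma(V)$ lies in one component $O$ of $\Sigma(V^{+r/2})$. Let $\Omega$ be $O$ with its holes filled in. We must join any $p\notin\Sigma(V^{+r})$ to infinity outside $O$.

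First we reach the preimage of the circle $|z|=0.55$. If $p\in\Sigma(B(0,0.55))$, we lift a ray that avoids the convex set $V^{+r}$. By \eqref{cluster} the lift avoids $O$. Otherwise, any path from $p$ towards $O$ meets that preimage before it meets $O$. Next we lift an arc of the circle, up to the last point of the circle visited by $\eta$. From there we follow the successive active edges. They avoid $\Sigma(B(0,0.54))$, and they go to infinity by (W1).

\textsc{Degree.} By lifting short arcs of the circle $|z|=1/3$ we get a loop $\Gamma$ whose image winds once around $0$. By (R2), $\Gamma$ and $\Sigma(B(0,0.1))$ lie in a simply connected domain on which $F$ is defined. Also by (R2), $\Sigma(B(0,0.1))$ lies in a connected set disjoint from $\Gamma$. So all the preimages of a generic point near $0$ have the same index $k$ with respect to $\Gamma$. The winding number of $F\circ\Gamma$ is then $1=k\deg F$, and hence $\deg F=\pm1$.
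\end{proof}

From now on we orient $\mathbf T$ so that $F$ has degree $+1$.

\subsection{Locality}
Given $h$, the points $z_i$ and the images of the cuts are Poisson processes in the plane. For $B(z,s)\subset\D$ put
$$
Y(z,s)=h_s(z)+Q\log s+\gamma^{-1}\log n .
$$
The \emph{local data} in $B(z,s)$ consist of $Y(z,s)$ together with $h-h_s(z)$, $h^{\rm IG}$, the points $z_i$ and the cuts, all restricted to the ball and rescaled to $\D$. Of the marks we keep only the order.

Let $\mathbf P_y$ be the following law for such data. The number $Y$ equals $y$. The two fields are $\hat h$ and an independent copy of $h^{\rm IG}$. The points and the cuts are Poisson processes for the mass measure of $\hat h+y$. This law does not depend on $n$.

\begin{lemma}\label{markov}
Take disjoint balls $B(z,d)$ whose doubles lie in $\D\setminus\{0\}$, and let $s\le d/4$. Let $\cG$ be generated by $h|_\D$ and $h^{\rm IG}$ outside these balls. Given $\cG$, the local data in the balls $B(z,s)$ are independent, and $h_s(z)-h_d(z)$ is centered Gaussian with variance $\log(d/s)$. Given $\cG$ and this increment, the law of the local data in $B(z,s)$ is within total variation distance $\Xi_z(s/d)^c$ of $\mathbf P_{Y(z,s)}$. Here $\Xi_z$ is $\cG$-measurable and has a uniformly Gaussian tail.
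\end{lemma}
\begin{proof}
Independence is the Markov property of the two fields. In logarithmic polar coordinates around $z$, the circle average of each field is a Brownian motion. Its $k$th Fourier modes are independent Ornstein--Uhlenbeck processes of rate $k$, started from the Fourier coefficients of the harmonic extension. These coefficients are at most $C2^k\Xi$, where $\Xi$ is the oscillation of the harmonic extension on $B(z,d/2)$. The variable $\Xi$ has a Gaussian tail.

After time $\log(d/s)$, the total relative entropy of the modes with respect to equilibrium is at most $C(1+\Xi^2)(s/d)^2$. Pinsker's inequality turns this into a bound in total variation. The circle average of $h^{\rm IG}$ lives on a circle, where it is within $C(s/d)^c$ of uniform.
\end{proof}

Fix $\alpha\in(-2,\gamma]$ and small constants $\delta\gg\delta'>0$. Let $P$ be a square of side $r$ and center $z$, let $\Lambda$ be large, and put $s=\Lambda r$. We call $P$ \emph{tame} if:
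\begin{enumerate}[(a)]
\item the interval $J$ between the first and last visits to $B(z,4r)$ satisfies $\eta(J)\subset B(z,\Lambda^\delta r)$;
\item some node $I$ satisfies $B(z,\Lambda^{2\delta}r)\subset\eta(I)\subset B(z,\Lambda^{1/2}r)$;
\item all visits to $B(z,2\Lambda^{1/2}r)$ occur during one excursion in $B(z,s/2)$;
\item $\mu_\alpha(B(z,3\Lambda^\delta r))\le\Lambda^{-\delta'}\mu_\alpha(B(z,\Lambda^{2\delta}r))$.
\end{enumerate}
In (b) we use the description of nodes by their marks, so that tameness is a property of the local data in $B(z,s)$.

If $P$ is tame, restart in the smallest node satisfying (b), and glue the triangles of $J$ according to the new letters. Define a map $F^*$ by the same rule as $F$ on the triangles with $z_i\in B(z,3.5r)$. Let $\Sigma^*$ be the preimage of $B(z,3r)$. If $F^*$ is a proper map of degree $\pm1$ on the open surface $\Sigma^*$, we orient $\Sigma^*$ so that the degree is $+1$, and call $(\Sigma^*,F^*)$ the \emph{local copy} at $P$. Quantities computed from the local copy are set to $0$ when it does not exist.

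By (c), (S3) and the scaling of masses and lengths, the rescaled local copy is a function of the local data that does not involve $n$. Its law under $\mathbf P_y$ is invariant under rotations of the target.

A tame square is \emph{spoiled} if the restart changes a letter in $J$. Suppose that $\cE'_n$ holds, that $z\in B(0,1/2)$ and $B(z,r)$ is $A$-fine, and that $P$ is tame and not spoiled. Then \eqref{cluster} and (W3) show that the local copy is the true pair $(\Sigma(B(z,3r)),F)$.

\begin{lemma}\label{tame}
\begin{enumerate}[(i)]
\item Under $\mathbf P_y$, the square is tame with probability $1-O(\Lambda^{-c})$, uniformly in $y$. The same holds if we add to $\hat h$ a bounded function and the function $-\alpha\log|\cdot-w|$, where $|w|\le1/\Lambda$.
\item Let a square $S\subset B(0,1/2)$ be divided into squares $P$ of side $r$ such that all the balls $B(z_P,r)$ are $A$-fine. On $\cE'_n$, the union of the spoiled squares has $\mu_\alpha$-measure $\lesssim\Lambda^{-\delta'}\mu_\alpha(S^{+s})$.
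\end{enumerate}
\end{lemma}
\begin{proof}
(i) Conditions (a) and (c) follow from (S2). Condition (d) follows from (G3) after rescaling by $\Lambda^{2\delta}r$.

For (b), rescale by $\Lambda^{1/2}r$ and normalize the additive constant at that scale. By (S2) and (G3), the ball $B(z,\Lambda^{2\delta}r)$ is covered during an interval $J_1$ of mass at most $\Lambda^{-c}$, with $c$ independent of $\delta$. Let $J_2\supset J_1$ be the corresponding excursion in $B(z,\Lambda^{1/2}r)$. By (S1) and (G3), both components of $J_2\setminus J_1$ have mass at least $\Lambda^{-C\delta}$. These statements fail with probability at most a negative power of $\Lambda$. Except with probability $2\Lambda^{C\delta-c}$, each component then contains a cut whose mark is smaller than all the marks in $J_1$. The two such cuts closest to $J_1$ bound a suitable node.

(ii) Assign to each spoiled square its node $I$ and a step of $J$ whose letter is changed. By (a), the squares assigned to a given pair all lie in $B(z_P,3\Lambda^\delta r)$, where $P$ is any one of them. By (d), their total measure is at most $\Lambda^{-\delta'}$ times that of the interior of $\eta(I)$. By Lemma \ref{kmt}, each node has $\lesssim1$ changed letters, and the interiors of the sets $\eta(I)$ overlap $\lesssim1$ times.
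\end{proof}

\section{Almost holomorphic maps}\label{s3}
This section is deterministic. It uses only that $F$ is piecewise affine, proper, of degree one, and regular. We assume that no vertex is mapped to a line of the grids considered, which holds almost surely.

For an open square $P$, let $H_P$ be the harmonic function on $\Sigma(P)$ with $H_P-F\in W^{1,2}_0(\Sigma(P))$. Put
$$
e(P)=\frac1{|P|}\int_{\Sigma(P)}|\partial\bar H_P|^2,\qquad
m(P)=\frac1{|P|}\int_{\Sigma(P)}\langle\partial\bar H_P,\partial H_P\rangle .
$$
The first quantity measures the failure of holomorphicity. The second is the averaged Hopf differential mentioned in the introduction. It changes sign when the target is rotated by $\pi/2$ around $z_P$.

We call $G$ a \emph{modification of mesh $r$} if $G=H_P$ on each square $P$ of a dyadic grid of side at most $r$. By the maximum principle, $H_P$ takes its values in $\bar P$. Its energy is at most that of $F$. Since it has the boundary values of $F$, we have $\int\varphi(G)J_G=\int\varphi(z)\,dz$ for every test function $\varphi$.

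\subsection{Smoothing}
Fix a smooth probability density $\rho$ supported in $B(0,1/4)$. Let $G$ be a modification of mesh $r$, let $\ell\ge10r$, and put $\rho_z=\ell^{-2}\rho((G-z)/\ell)$. This function is supported in $\Sigma(B(z,\ell/2))$. We have $\int\rho_zJ_G=1$ for each $z$, and $\int\rho_z\,dz=1$ at each point of the surface. For a holomorphic function $f$ on the surface, set
$$
\tilde f(z)=\int f\rho_zJ_G .
$$

\begin{lemma}\label{smooth}
Suppose that $F$ is $(K,r)$-regular on $B(w,6\ell)$ and that $f$ is holomorphic on $\Sigma(B(w,5\ell))$. Put $\mathcal D^2=\ell^{-2}\int_{\Sigma(B(w,5\ell))}|df|^2$. Then for $z\in B(w,\ell)$,
\begin{equation}\label{deriv}
\partial\tilde f(z)=\int\rho_z\langle df,\partial G\rangle,\qquad
\bar\partial\tilde f(z)=-\int\rho_z\langle df,\partial\bar G\rangle,
\end{equation}
and $|\nabla\tilde f(z)|\le CK^{1/2}\mathcal D$. On $\Sigma(B(w,\ell))$ we have $|f-\tilde f\circ F|\le CK^{3/2}\ell\,\mathcal D$.
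\end{lemma}
\begin{proof}
By the chain rule, $(\partial_z\rho_z)J_G=-\frac i2d\rho_z\wedge d\bar G$ and $(\partial_{\bar z}\rho_z)J_G=-\frac i2dG\wedge d\rho_z$. Stokes' formula gives \eqref{deriv}. The gradient bound follows from Cauchy--Schwarz, because $\int\rho_z|dG|^2\le CK$.

By the coarea formula and (R1), there is a generic $t\in[2\ell,3\ell]$ such that the total variation of $f$ along $\{|F-z|=t\}$ is at most $CK^{1/2}\ell\mathcal D$. By (R2), $\Sigma(B(z,\ell))$ lies in a single component of $\Sigma(B(z,t))$. The outer boundary of that component is a Jordan curve in the level set. By (R2) again, the domain that it bounds lies in $\Sigma(B(z,4\ell))$. By the maximum principle, the oscillation of $f$ on $\Sigma(B(z,\ell))$ is at most $CK^{1/2}\ell\mathcal D$. The last claim follows, since $\int\rho_zJ_G=1$ and $\int\rho_z|J_G|\le CK$.
\end{proof}

\subsection{The contraction lemma}
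\begin{lemma}\label{contract}
Let $K$ be a sufficiently large power of two, let $\eps=K^{-7}$, and let $a\ge1/K$. Let $S$ be a dyadic square, divided into $\eps^{-4}$ equal squares $S'$ of side $r$. Let each of these be divided into dyadic squares $P$ of a common size. Suppose that $F$ is $(K,r)$-regular on $S$. Suppose that in every $S'$ the average of $e(P)$ is at most $a$, and the average of $m(P)$ has modulus at most $\eps$. Then $e(S)\le0.99\,a$.
\end{lemma}
\begin{proof}
Rescale so that $S$ has side $1$. Then $r=\eps^2$, and we take $\ell=\eps$. Let $G=H_P$ on each $P$. Put $\omega_0=\partial\bar G$ and $\omega=\partial\bar H_S$. The form $\omega$ is holomorphic. Since $G-H_S\in W_0^{1,2}$, Stokes' formula shows that $\omega_0-\omega$ is orthogonal to $\omega$. Hence
$$\|\omega\|^2+\|\omega-\omega_0\|^2=\|\omega_0\|^2\le a .$$
Suppose that $\|\omega\|^2>0.99a$. Then $\|\omega-\omega_0\|^2\le a/100$ and $\|\omega_0\|^2\ge0.99a$.

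Let $\chi:S\to[0,1]$ vanish within distance $\sqrt\eps$ of $\partial S$, equal $1$ beyond distance $2\sqrt\eps$, and satisfy $|\nabla\chi|\le C/\sqrt\eps$. The preimage of the layer of width $3\sqrt\eps$ along $\partial S$ carries at most $C\sqrt\eps\,a\le a/100$ of $\|\omega_0\|^2$. Therefore
\begin{equation}\label{c1}
\int\chi(F)|\omega|^2\ge\big(\sqrt{0.98a}-\sqrt a/10\big)^2\ge a/2 .
\end{equation}
By (R2), we can write $\omega=df$ on the preimage of a $10\ell$-neighborhood of the support of $\chi$. We show that the holomorphic function $f$ reverses orientation on average, which is absurd.

\textsc{The holomorphic derivative is small.} On each $\Sigma(S')$ the weight $\rho_z$ varies by at most $C\eps\ell^{-2}$. Our assumptions therefore give, for $z$ in the support of $\chi$,
$$
\int\rho_z|\omega_0|^2\le2a,\qquad
\int\rho_z|\partial G|^2\le1+2a,\qquad
\Big|\int\rho_z\langle\omega_0,\partial G\rangle\Big|\le CK\eps .
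$$
The second bound follows from the first and from $\int\rho_zJ_G=1$. By \eqref{deriv},
$$|\partial\tilde f(z)|^2\le2(1+2a)\int\rho_z|\omega-\omega_0|^2+CK^2\eps^2 .$$
Integrating in $z$, we get
\begin{equation}\label{c2}
\int\chi|\partial\tilde f|^2\le\frac{a+2a^2}{50}+CK^2\eps^2 .
\end{equation}

\textsc{The antiholomorphic derivative is large.} By \eqref{deriv}, $-\int\chi\,\bar\partial\tilde f=\int\chi'\langle\omega,\omega_0\rangle$, where $\chi'=\int\chi(z)\rho_z\,dz$. The function $\chi'$ lies in $[0,1]$, and it equals $1$ off the preimage of the boundary layer. The real part of the integral is thus at least $0.98a-a/10$. By Cauchy--Schwarz,
\begin{equation}\label{c3}
\int\chi|\bar\partial\tilde f|^2\ge a^2/2 .
\end{equation}

\textsc{The Jacobians agree.} Put $g=\tilde f\circ F$. Since $F$ has degree one,
$$\int\chi(F)J_g=\int\chi\,\big(|\partial\tilde f|^2-|\bar\partial\tilde f|^2\big),$$
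whereas $J_f=|\omega|^2$. Write $J_f-J_g=\frac i2\big(d(f-g)\wedge d\bar f+dg\wedge d\overline{(f-g)}\big)$, multiply by $\chi(F)$, and integrate by parts. Cover the support of $\chi$ by squares of side $\ell$. By Lemma \ref{smooth}, the preimage of one such square contributes at most
$$
C\eps^{-1/2}\sup|f-g|\;\|dF\|\,(\|df\|+\|dg\|)
\le C\eps^{-1/2}\cdot K^{3/2}\ell\mathcal D\cdot K^{1/2}\ell\cdot K\ell\mathcal D .
$$
The sum of $\ell^2\mathcal D^2$ over these squares is at most $Ca$. Hence $|\int\chi(F)(J_f-J_g)|\le CK^3\sqrt\eps\,a$. Together with \eqref{c1}--\eqref{c3}, this gives
$$
\frac{a+a^2}2\le\frac{a+2a^2}{50}+CK^{-12}+CK^{-1/2}a .
$$
This is impossible for $a\ge1/K$ and $K$ large.
\end{proof}

\section{Uniformization at all scales}\label{s4}

\subsection{Cancellation}
\begin{proposition}\label{cancel}
There is an event $\cE_n\subset\cE_n'$ of high probability on which the following holds. Let $\Lambda\in[\log n,n]$ be a power of two. Let $S\subset B(0,1/2)$ be a dyadic square, divided into $\Lambda^8$ squares $P$ of side $r$ such that all the balls $B(z_P,r)$ are $A$-fine. Then the average of the $m(P)$ has modulus $\lesssim\Lambda^{-c}$.
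\end{proposition}
\begin{proof}
By (E3) only polynomially many pairs $(S,\Lambda)$ matter. Fix one, and define tame squares with $\alpha=0$. Let $m^*(P)$ be $m(P)$ computed in the local copy, replaced by $0$ if its modulus exceeds $A$. A quarter turn preserves the law of the local copy under $\mathbf P_y$ and changes the sign of $m^*$. So $m^*$ has mean zero under every $\mathbf P_y$.

Put $d=\Lambda^2r$. Discard the squares within distance $2d$ of the origin; they form a fraction $O(\Lambda^{-4})$. Split the others into sublattices of spacing $4d$, each with about $\Lambda^4/16$ elements. Apply Lemma \ref{markov} to each sublattice. Except with superpolynomially small probability, all the $\Xi_z$ are at most $\log n$. In that case, given $\cG$, the variables $m^*(P)$ are independent with means $\lesssim\Lambda^{-c}$ in modulus. By Lemma \ref{tame}(i), the same is true of the indicators that $P$ is not tame. By Hoeffding's inequality both averages are $\lesssim\Lambda^{-c}$, except with probability $Ce^{-c\Lambda^2}$. We now take a union bound.

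On $\cE_n'$ we have $|m(P)|\le A$. Moreover $m(P)=m^*(P)$ when $P$ is tame and not spoiled. Lemma \ref{tame}(ii) bounds the fraction of spoiled squares.
\end{proof}

\subsection{Conformal charts}
\begin{proposition}\label{chart}
There is a constant $C_1$ such that the following holds on $\cE_n$. Let $D$ be a power of two with $A\le D\le2\exp((\log n)^{1/3})$. Suppose that $B(z,10r)\subset B(0,1/2)$ and that $B(z,r)$ is $\exp(C_1\log^2D)$-fine. Then there is an injective holomorphic function $\phi_{z,r}$ on $\Sigma(B(z,4r))$ with $|\phi_{z,r}-F|\le r/D$, whose image contains $B(z,3r)$.
\end{proposition}
\begin{proof}
Rescale so that $r=1$. Put $K=D^{20}$ and $\eps=K^{-7}$. Take $\Lambda=D^C$ so large that the bound of Proposition \ref{cancel} is below $\eps$. Consider nested dyadic grids with ratio $\eps^{-2}\Lambda^4$ between consecutive sides. Let the coarsest have side between $1/(2K)$ and $1/K$, and use $\lceil200\log K\rceil+1$ grids. The finest side is then at least $\exp(-C\log^2D)$. If $C_1$ is large, all balls of that radius centered in $B(z,9)$ are $A$-fine.

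On the finest grid $e(P)\le A$, by (R1). By Lemma \ref{contract} and Proposition \ref{cancel}, an upper bound $a\ge1/K$ for $e$ on one grid gives the bound $0.99a$ on the next. Hence $e\le1/K$ on the squares of the coarsest grid that lie in $B(z,8)$. The corresponding modification $G$ satisfies $\|\partial\bar G\|^2\le C/K$ on $\Sigma(B(z,7))$.

Take a simply connected domain $\Omega$ between $\Sigma(B(z,6))$ and $\Sigma(B(z,7))$. Let $H$ be harmonic on $\Omega$ with $H-G\in W_0^{1,2}(\Omega)$, and write $\partial H=d\phi$ with $\phi$ holomorphic. By Stokes' formula and orthogonality,
$$
\|d\phi-\partial G\|=\|\partial\bar H-\partial\bar G\|\le\|\partial\bar G\|\le CK^{-1/2}.
$$
Apply Lemma \ref{smooth} with regularity constant $A$ and $\ell=K^{-1/4}=D^{-5}$. Both $\int\rho_w|d\phi-\partial G|^2$ and $\int\rho_w|\partial\bar G|^2$ are $O(\ell^2)$, and so $\int\rho_w|\partial G|^2=1+O(\ell^2)$. By \eqref{deriv}, $\partial\tilde\phi=1+O(\ell)$ and $\bar\partial\tilde\phi=O(\ell)$ on $B(z,5)$. Also $\mathcal D^2\le CA$, so that $|\phi-\tilde\phi\circ F|\le CA^2\ell$. After adding a constant to $\phi$, we get $|\phi-F|\le1/D$ on $\Sigma(B(z,5))$.

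The linear homotopy from $F$ to $\phi$ shows that $\phi$ has degree one over $B(z,4.5)$. Being holomorphic, $\phi$ takes each value in that ball exactly once on $\Sigma(B(z,5))$.
\end{proof}

Put $M=\exp((\log\log n)^3)$. Let $\fr(z)$ be the smallest $r$ for which $B(z,r)$ is $M$-fine. Thus $\fr(z)$ is $M$ times the diameter of some cell within distance $\fr(z)$ of $z$. On $\cE_n$ we have $n^{-C}\le\fr(z)\le n^{-c}$.

\begin{theorem}\label{allscales}
On $\cE_n$ there is an injective holomorphic function $\phi$ on $\Sigma(B(0,1/5))$, with $|\phi-F|\le\exp(-(\log n)^{1/3})$ and with image containing $B(0,3/20)$, which has the following properties.
\begin{enumerate}[(i)]
\item If $z\in B(0,1/10)$ and $\fr(z)\le r\le1/100$, then $\phi(\Sigma(B(z,r)))$ has diameter at most $Cr$ and contains a disc of radius $cr$.
\item If $F(p),F(p')\in B(0,1/10)$ and $|F(p)-F(p')|\ge\fr(F(p))$, then
$$\frac{\phi(p)-\phi(p')}{F(p)-F(p')}=1+O\Big(\frac1{\log n}\Big).$$
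\end{enumerate}
\end{theorem}
\begin{proof}
Let $\phi=\phi_{0,1/20}$, with the largest allowed $D$. For $\fr(z)\le r\le1/100$, Proposition \ref{chart} with $D=A$ gives a chart $\phi_{z,r}$. The map $g_r=\phi\circ\phi_{z,r}^{-1}$ is univalent on $B(z,3r)$. Near $z$ we have $g_{r/2}=g_r\circ(\phi_{z,r}\circ\phi_{z,r/2}^{-1})$, and the inner map is within $2r/A$ of the identity on $B(z,r)$. Cauchy's estimate and Koebe's distortion theorem give $g'_{r/2}(z)/g'_r(z)=1+O(1/A)$. For $r\ge1/200$ we have $g_r'(z)=1+O(1/A)$ directly. There are $O(\log n)$ scales, so $g_r'(z)=1+O(A^{-1}\log n)$ for all $r$.

The set $\phi_{z,r}(\Sigma(B(z,r)))$ lies between $B(z,r/2)$ and $B(z,2r)$. So (i) follows from Koebe's theorems.

For (ii), take $z=F(p)$ and $r=|F(p)-F(p')|\log n$. If $r>1/100$, use the uniform bound on $\phi-F$. Otherwise, $\phi_{z,r}$ satisfies (ii) in place of $\phi$, and $g_r'=1+O(1/\log n)$ on $B(z,2r/\log n)$.
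\end{proof}

\section{The KPZ relation}\label{s5}
Fix $x$, $\Delta$ and $\alpha$ as in Theorem \ref{main}. Equation \eqref{kpz} is equivalent to $2x+\alpha Q=2+\alpha^2/2$. It enters the proof through the resulting identity
\begin{equation}\label{key}
n^{-\alpha/\gamma}s^{2x}=s^{2+\alpha^2/2}e^{\alpha h_s(z)}\cdot e^{-\alpha Y(z,s)} .
\end{equation}
On $\cE_n$ put
$$
\nu_n=n^{-\alpha/\gamma}\sum_{T_i:\ z_i\in B(0,1/10)}\size(\phi(T_i))^{2x}\,\delta_{z_i},
$$
and put $\nu_n=0$ off $\cE_n$. In the next three subsections all squares are dyadic. They lie in a fixed compact subset of $B(0,1/10)\setminus\{0\}$, on which the constants may depend. There $h-\hat h$ is bounded.

\subsection{Rough bounds}
\begin{lemma}\label{apriori}
If $S$ has side at least $n^{-c}$ and $K\ge1$, then
$$E\big(\nu_n(S)-K\mu_\alpha(S)\big)_+\le M^CK^{-c}|S|.$$
If $S$ is fixed, then $E\nu_n(S)\ge M^{-C}$.
\end{lemma}
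\begin{proof}
For a square $P$ of side $r$ put $B_P=B(z_P,5r)$, $Y=Y(z_P,10r)$ and $u_P=r^{2+\alpha^2/2}e^{\alpha h_{10r}(z_P)}$. Define $U_1,U_2,U_3$ by
$$
n\mu(B_P)=e^{\gamma Y}U_1,\qquad n\min_B\mu(B)=e^{\gamma Y}U_2,\qquad\mu_\alpha(P)=u_PU_3,
$$
where $B$ ranges over the balls of radius $r/M^2$ in $B_P$. By (G1), these variables are independent of $u_P$, and $Eu_P\asymp|P|$. By (G2), $U_1$ and $U_3$ have a bounded moment of some order $p>1$, and bounded negative moments. Also $EU_2^{-k}\le M^{C(k)}$ for every $k$.

Work on $\cE_n$. Call $P$ \emph{critical} if it contains a point $z$ with $r\le\fr(z)<2r$. Critical squares have $O(\log n)$ possible sizes, and every point lies in one. For such $P$ and $z$, the ball $B_P$ contains a cell of diameter at least $r/M$. So (E3) gives $e^{\gamma Y}U_2\lesssim1$. The ball also contains at least $cM^2$ cells. So by (E4), $e^{\gamma Y}U_1\ge1$, and $B_P$ contains at most $3e^{\gamma Y}U_1$ points $z_i$.

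\textsc{Upper bound.} By \eqref{cluster} and Theorem \ref{allscales}(i), $\size\phi(T_i)\le C\fr(z_i)$. Assign $T_i$ to the critical square determined by $z=z_i$. By \eqref{key}, the triangles assigned to $P$ contribute to $\nu_n$ at most
$$
Cu_Pe^{(\gamma-\alpha)Y}U_1\lesssim u_P\xi,\qquad\text{where }\xi=U_1U_2^{-\Delta}.
$$
For $K'>0$ we have $u_P\xi\le K'\mu_\alpha(P)+u_P\xi\mathbf 1_{\xi>K'U_3}$. For small $c$, H\"older's inequality bounds the mean of the last term by
$$C|P|K'^{-c}E[\xi^{1+c}U_3^{-c}]\le M^CK'^{-c}|P|.$$
Sum over the $O(\log n)$ sizes and over $P\subset S$, with $K'=K/(\log n)^C$.

\textsc{Lower bound.} We first check that the diameter of $\phi(T_i)$ is $\lesssim$ its inradius. At a vertex of degree $k$, the flat disc of radius $\sqrt3/2$ is mapped conformally onto $\D$ by a power $6/k$. The third of $T_i$ that is closest to this vertex is sent into $B(0,1-c/k)$, and its image contains a disc of radius $c/k$. Since $k\le\log^2n$, Koebe's theorems give the claim.

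Let $P$ be critical. By Theorem \ref{allscales}(i), the images of the triangles with $z_i\in B_P$ cover a disc of radius $cr$. There are $\lesssim U_1/U_2$ of them, so one has size $\gtrsim r\sqrt{U_2/U_1}$. By \eqref{key} and the two bounds on $e^{\gamma Y}$,
$$
\nu_n(B_P)\gtrsim\mu_\alpha(P)/\xi',\qquad\text{where }\xi'=U_3(1+U_1+1/U_2)^C .
$$
As before, $E[\mu_\alpha(P);\xi'>K]\le M^CK^{-c}|P|$. Let $S'$ be a fixed square whose closure lies inside $S$. The balls $B_P$ overlap $\lesssim1$ times. Hence
$$E\nu_n(S)\gtrsim K^{-1}\big(E[\mu_\alpha(S');\cE_n]-M^CK^{-c}\big),$$
and we take for $K$ a large power of $M$.
\end{proof}

\subsection{A local approximation}
Fix a large $n_0$ and put $\Lambda=2^{\lfloor(\log n_0)^{1/4}\rfloor}$. We let $n$ range over $[n_0^{1/2},n_0^2]$. Every fixed positive power of $\Lambda$ is much larger than $M^C$ and much smaller than $\exp((\log n)^{1/3})$.

Let $P$ have side $r$, where $r\ge\Lambda^{-C}$ for some fixed $C$. Put $s=\Lambda r$ and
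$$w_P=r^2s^{\alpha^2/2}e^{\alpha h_s(z_P)}.$$
A \emph{local chart} is an injective holomorphic function $\phi^*$ on the local copy $\Sigma^*$, with $|\phi^*-F^*|\le r/\Lambda$, whose image contains $B(z_P,2r)$. Let $\nu^*(P)$ be the supremum over local charts of
$$n^{-\alpha/\gamma}\sum\size(\phi^*(T_i))^{2x},$$
where the sum is over the triangles of $\Sigma^*$ with $z_i\in P$. It is $0$ if there is no local chart. Let $K=\Lambda^{\delta''}$ for a sufficiently small constant $\delta''>0$, and set
$$
X_P=\min\big(\nu^*(P),\ K\mu_\alpha(P),\ \Lambda^4w_P\big).
$$
By \eqref{key}, the ratio $X_P/w_P\in[0,\Lambda^4]$ is a function of the local data in $B(z_P,s)$. This function depends on $\Lambda$, but not on $n$ or $P$. Let $\theta(y)$ be its mean under $\mathbf P_y$.

\begin{lemma}\label{local}
If $S$ has side at least $s$ and is divided into squares $P$ of side $r$, then for large $n_0$
$$E\Big|\nu_n(S)-\sum_{P\subset S}X_P\Big|\le\Lambda^{-c}|S|.$$
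\end{lemma}
\begin{proof}
The complement of $\cE_n$ contributes at most $\Lambda^Cn^{-c}|S|$. Suppose that $\cE_n$ holds and that $P$ is tame and not spoiled. Then $\phi$ is a local chart. Any other local chart is obtained by composing $\phi$ with a map within $2r/\Lambda$ of the identity on $B(z_P,2r)$. That map has derivative $1+O(1/\Lambda)$ on $B(z_P,r)$. Hence $\nu^*(P)=(1+O(1/\Lambda))\nu_n(P)$. It follows that on $\cE_n$, for every $P$,
\begin{align*}
|\nu_n(P)-X_P|\le{}&\big(\nu_n(P)-K\mu_\alpha(P)\big)_+
+\big(K\mu_\alpha(P)-\Lambda^4w_P\big)_+\\
&+K\mu_\alpha(P)\big(C/\Lambda+\mathbf 1_{P\text{ not tame}}+\mathbf 1_{P\text{ spoiled}}\big).
\end{align*}
Lemma \ref{apriori} bounds the first term. For the second, fix $p\in(1,4/\alpha^2)$. By (G1) and (G2), $\mu_\alpha(P)/w_P$ is independent of $w_P$ and has $p$th moment at most $C\Lambda^{2p-2}$. So the second term has mean at most $CK^p\Lambda^{-2(p-1)}|P|$.

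By the Cameron--Martin formula, biasing by $\mu_\alpha(dw)$ adds $-\alpha\log|\cdot-w|$ to the field. So Lemma \ref{tame}(i) gives $E[\mu_\alpha(P);P\text{ not tame}]\le C\Lambda^{-c}|P|$. Lemma \ref{tame}(ii) handles the spoiled squares. We choose $\delta''$ small compared with all these exponents.
\end{proof}

\subsection{Identification of the limit}
\begin{proposition}\label{limit}
There is a constant $b\in(0,\infty)$ such that $\nu_n(S)-b\mu_\alpha(S)\to0$ in probability, for every dyadic square $S$ with closure in $B(0,1/10)\setminus\{0\}$.
\end{proposition}
\begin{proof}
Let $W$ be a standard Brownian motion, and put
$$v_t(y)=E\,\theta\big(y+W_t-(Q-\alpha)t\big).$$
For $t\ge1$, this function and its derivative are $O(\Lambda^4)$. Lemma \ref{markov} and an exponential tilt of the Gaussian increment give
\begin{equation}\label{cond}
E[X_P\mid\cG]=r^2d^{\alpha^2/2}e^{\alpha h_d(z_P)}
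\Big(v_{\log(d/s)}\big(Y(z_P,d)\big)+O\big(\Lambda^4\Xi_{z_P}(s/d)^c\big)\Big).
\end{equation}
The variable $h_d(z)$ is Gaussian with mean $-\gamma\log|z|$ and variance $\log(1/d)$. Taking expectations with $d$ fixed, we get
\begin{equation}\label{mean}
EX_P=|P|\,|z_P|^{-\alpha\gamma}
\Big(v_{\log(1/s)}\big(\gamma^{-1}\log n-\gamma\log|z_P|\big)+O(\Lambda^4s^c)\Big).
\end{equation}

\textsc{The function $v$ is almost constant.} Let $t_0=C_2\log\Lambda$ for a large integer $C_2$, and let $t_1=t_0+\log2$. Fix a point $z_0$, and let $S$ be the square of side $\Lambda^{-5}$ that contains it. We compute $E\nu_n(S)$ twice, by Lemma \ref{local} and \eqref{mean}, once with $s=e^{-t_0}$ and once with $s=e^{-t_1}$. Comparing the results gives
$$|v_{t_1}(y)-v_{t_0}(y)|\le C\Lambda^{-c}\qquad\text{at }y=\gamma^{-1}\log n-\gamma\log|z_0|.$$
As $n$ varies, this covers all $y\in[0.6y_0,1.4y_0]$, where $y_0=\gamma^{-1}\log n_0$.

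We have $v_{t_1}=\varphi*v_{t_0}$, where $\varphi$ is a fixed Gaussian density. Its mean is nonzero because $\alpha<Q$. So the only real zero of $\hat\varphi-1$ is a simple zero at $0$. The function $i\xi\hat\varphi(\xi)/(\hat\varphi(\xi)-1)$ is therefore analytic and rapidly decreasing in a horizontal strip. It is the Fourier transform of an exponentially decaying function $k$, and
$$v_{t_1}'=k*(v_{t_1}-v_{t_0}).$$
Thus $v_{t_1}'=O(\Lambda^{-c})$ on $[0.8y_0,1.2y_0]$. Since $y_0\lesssim1$, there is a number $b(n_0)$ such that
\begin{equation}\label{flat}
v_{t_1}(y)=b(n_0)+O(\Lambda^{-c})\qquad\text{for }y\in[0.8y_0,1.2y_0].
\end{equation}

\textsc{The constant converges and is positive.} Now let $S$ be a fixed square. By Lemma \ref{local}, \eqref{mean} and \eqref{flat},
$$
E\nu_n(S)=\big(b(n_0)+O(\Lambda^{-c})\big)\int_S|z|^{-\alpha\gamma}dz
\qquad\text{for }n\in[n_0,2n_0].
$$
Hence $|b(n)-b(n_0)|\le Ce^{-c(\log n_0)^{1/4}}$ for such $n$. Summing over dyadic ranges shows that $b(n)$ has a finite limit $b$, with $|b(n)-b|\le Ce^{-c(\log n)^{1/4}}$. On the other hand, Lemma \ref{apriori} gives $b(n)\ge M^{-C}$, which is much larger than this error. So $b>0$.

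\textsc{Law of large numbers.} Take $n=n_0$, $d=\Lambda^{-C_3}$ and $s=de^{-t_1}$. Split the squares $P\subset S$ into $16(d/r)^2$ sublattices of spacing $4d$. Each sublattice has its own $\sigma$-field $\cG$, given which its variables $X_P$ are independent. Fix $p\in(1,2)$ with $p<4/\alpha^2$. We have $EX_P^p\le C\Lambda^{4p}r^{2p}s^{-\alpha^2p(p-1)/2}$. The von Bahr--Esseen inequality, applied to each sublattice, gives
$$
\Big\|\sum_P\big(X_P-E[X_P\mid\cG]\big)\Big\|_{L^p}
\le C\Lambda^4d^{2-2/p}s^{-\alpha^2(p-1)/2}
\le\Lambda^{C}d^{(p-1)(2/p-\alpha^2/2)} .
$$
The last constant $C$ does not depend on $C_3$. So this tends to $0$ if $C_3$ is a large integer.

Finally, $Y(z_P,d)\in[0.8y_0,1.2y_0]$ and $\Xi_{z_P}\le\log n$, except with probability smaller than any power of $1/\Lambda$. By \eqref{cond}, \eqref{flat} and Lemma \ref{local},
$$
\nu_n(S)-b\sum_Pr^2d^{\alpha^2/2}e^{\alpha h_d(z_P)}\longrightarrow0\quad\text{in }L^1 .
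$$
Since $d\to0$ and $r/d\to0$, the sum converges in probability to $\mu_\alpha(S)$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
Fix a large $\lambda$ and use the coupling with $n=\frac32\lambda N$. Two thirds of the steps create a triangle, and $\phi$ maps $T_i$ within $o(1)$ of $z_i$. So the image under $\phi$ of the flat area, counted in units of $N$ triangles, converges in probability to $\lambda\mu$ on $B(0,1/10)$. Define $R_\lambda$ by $\lambda\mu(B(0,R_\lambda))=1$. The field
$$h^\lambda=h(R_\lambda\,\cdot)+Q\log R_\lambda+\gamma^{-1}\log\lambda$$
has the law of $h^*$. Moreover $R_\lambda\to0$ as $\lambda\to\infty$.

Replace $\psi_N$ by $\phi/R_\lambda$ in the measure of Theorem \ref{main}. Recall that $1-\Delta=\alpha/\gamma$. By Proposition \ref{limit}, this measure converges in probability, on $B(0,1/(10R_\lambda))\setminus\{0\}$, to
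$$
b\,(3\lambda/2)^{\alpha/\gamma}R_\lambda^{-2x}\mu_\alpha(R_\lambda\,\cdot)
=b\,(3/2)^{\alpha/\gamma}e^{\alpha h^\lambda}dz .
$$
The equality uses $2x+\alpha Q=2+\alpha^2/2$ once more.

It remains to compare $\phi/R_\lambda$ with $\psi_N$. The map $\psi_N\circ(\phi/R_\lambda)^{-1}$, or its complex conjugate, is univalent on $B(0,1/(10R_\lambda))$. It vanishes at a point that tends to $0$. By Koebe's distortion theorem, on any fixed ball it is a linear similarity up to a relative $C^1$ error $O(R_\lambda)+o(1)$. The normalization of $\psi_N$ and the convergence of the area force the ratio of this similarity to tend to $1$, as $N\to\infty$ and then $\lambda\to\infty$. Its orthogonal part is uniform and independent of everything else, and the law of $h^*$ is invariant under $O(2)$.

This proves the theorem with $C_x=b(3/2)^{\alpha/\gamma}$. The coupling does not depend on $x$, so the convergence is joint.
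\end{proof}

\begin{proof}[Proof of Corollary \ref{geo}]
The set of $w$ for which $X+w$ meets $T$ is $T-X$. Its area lies between $|X^{+\eps}|$ with $\eps$ the inradius of $T$, and $|X^{+\eps}|$ with $\eps$ the diameter of $T$. Theorem \ref{main} with $x=2$ shows that the largest diameter in $\mathcal T_N$ tends to $0$. The chaos gives finite positive mass to annuli. So Theorem \ref{main}, applied with both sizes, gives the second assertion. Applied with $x\pm\eps'$ for small $\eps'$, it gives the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spec}]
By Theorem \ref{main}, $Z(x)=\sum_{T\in\mathcal T_N}(\diam T)^{2x}=N^{\tau(x)+o(1)}$, where $\tau(x)=(5-\sqrt{1+24x})/4$. The relation $\beta=-\tau'(x)/2$ maps $(0,2+Q)$ onto $(\beta_*,3/2)$, and
$$\tau(x)+2x\beta=\frac54-\frac3{16\beta}-\frac\beta{12}.$$
Markov's inequality gives the upper bound on the number of triangles.

The triangles of diameter above $N^{-\beta+\eps}$ contribute at most $Z(x+u)N^{2u(\beta-\eps)}$ to $Z(x)$. For small $u>0$ this is $o(Z(x))$. Using $x-u$, the same holds for the triangles of diameter below $N^{-\beta-\eps}$. So at least $N^{\tau(x)+2x(\beta-\eps)+o(1)}$ triangles have diameter above $N^{-\beta-\eps}$. The lower bound follows by continuity.

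In particular the largest diameter is at least $N^{-\beta_*+o(1)}$. It is at most $Z(x)^{1/(2x)}$, and $\tau(x)/(2x)\to-\beta_*$ as $x\uparrow2+Q$.
\end{proof}

\section{Discussion and comments}\label{s6}

\subsection{The range of weights}
At $x=2+Q$ the chaos becomes critical, so Theorem \ref{main} cannot extend further in its present form. Negative weights raise a different problem. A triangulation with $N$ faces contains thin tubes of length of order $\log N$, and such a tube shrinks the triangles at its end by a power of $N$. We therefore expect the smallest triangles to depend on the details of the model.

\begin{question}
For which $x<0$ does the conclusion of Theorem \ref{main} hold?
\end{question}

\subsection{Sets that depend on the lattice}
Corollary \ref{geo} concerns sets that are independent of the uniformized map, and it averages over their position. By conformal invariance, independence holds for Brownian motion or SLE run on $\mathbf T$. It does not hold for simple random walk on the graph.

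\begin{question}
Does \eqref{kpz} hold for the frontier, the cut points and the loop erasure of simple random walk on the UIPT?
\end{question}

\subsection{Half-plane}
We have worked in the full plane, and we have neither used nor proved the hypothesis $(*)$ of \cite{Cu}. Section \ref{s3} does not depend on the model. A version of Theorem \ref{allscales} valid up to the boundary should give the boundary KPZ relation for the lengths of individual boundary edges in the setting of \cite{Cu}.

\end{document}
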